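\documentclass[11pt]{article}
\usepackage[a4paper,margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{corD}{Corollary D}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\one}{\mathbf 1}
\newcommand{\bt}{\mathbf t}
\newcommand{\bG}{\mathbf G}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}

\title{\bfseries One can hear the shape of a drum in white noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the law of the spectrum of the Anderson operator $H=-\Delta+\xi$, with $\xi$ a white noise, determines a closed Riemannian surface up to isometry and a bounded Lipschitz planar domain up to congruence. There is no assumption of genericity, analyticity, symmetry or curvature. In particular, white noise separates every pair of isospectral, non-isometric surfaces or drums.

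The proof rests on an identity for the moments of the heat trace, which shows that the law of the spectrum at one strength of the noise determines it at all smaller strengths. This reduces the problem to a deterministic rigidity theorem, which we prove by placing deep wells on the surface and measuring the echoes between them. As a by-product, a closed surface is determined by the set of spectra of its Schr\"odinger operators.
\end{abstract}

\section{Introduction}

Adding a Gaussian white noise $\xi$ to the Laplacian of a two-dimensional space $M$ gives the Anderson operator
\[
H=-\Delta+\xi .
\]
The noise is too rough to be an ordinary potential, and $H$ is defined as the limit of $-\Delta+\xi_\eps+c_\eps$, where $\xi_\eps$ is a mollification of $\xi$ and $c_\eps$ diverges logarithmically. This was carried out by Allez and Chouk \cite{AC} on the torus, by Labb\'e \cite{Lab} on boxes, by Mouzard \cite{Mou} and by Bailleul, Dang and Mouzard \cite{BDM} on closed surfaces, and by Matsuda and van Zuijlen \cite{MvZ} on bounded domains. The operator has a discrete spectrum $\lambda_0\le\lambda_1\le\cdots$, always listed with multiplicity. We ask how much of the geometry of $M$ is contained in the law of this random sequence.

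Without noise this is the question of Kac \cite{Kac}, and the spectrum does not determine the space. There are counterexamples among closed surfaces \cite{Vig,Sun} and among planar polygons \cite{GWW}. With noise, a few numerical invariants are known to be audible. The Weyl law of \cite{Mou,BDM} gives the area. On planar domains, Gaudreau Lamarre and Pan \cite{GLP} recover the area, the length of the boundary and the variance of the noise from a single sample. Bailleul, Dang and Mouzard \cite[Section 5]{BDM} express the equality of the spectral laws of two surfaces in terms of the partition function of the Anderson Gaussian free field, following the work of Dang \cite{Dang} on the usual free field. This leaves open what such an equality implies for the surfaces. We show that it implies that they are isometric.

\medskip

We call \emph{drum} either a closed connected smooth Riemannian surface, or a bounded connected Lipschitz open subset of $\R^2$ with the Dirichlet condition. We speak of the closed case and of the planar case. For planar drums, isometric means congruent.

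\begin{thmA}
If the spectra of the Anderson operators of two drums have the same law, then the two drums are isometric.
\end{thmA}

The finite part of $c_\eps$ is arbitrary and may differ between the two drums, so the law is only needed up to a deterministic translation. By rescaling the metric, the theorem holds for $-\Delta+\beta\xi$ with any fixed $\beta>0$, however small. It also applies to the Anderson Gaussian free field with covariance $(H+c)^{-1}$. Its partition function determines the numbers $\lambda_j+c$ \cite[Section 5]{BDM}, so the joint law of $c$ and of the partition function determines the surface.

Known reconstruction theorems for general metrics use data attached to the points of the space, such as traces of eigenfunctions \cite{BK} or the local counting function when the spectrum is simple \cite{WWX}. Here we observe eigenvalues only, and never the potential which produced them. Theorem A is a statement about the law. We do not know whether a single sample of the spectrum determines the drum.

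\medskip

Theorem A follows from a probabilistic statement and a deterministic one. Let $\kappa$ be the Gauss curvature, let $\|\cdot\|$ be the $L^2$ norm, and set
\[
L:=-\Delta+\kappa/3 .
\]

\begin{thmB}
Assume that the Anderson spectra of two drums $M_1,M_2$ have the same law. Then for every $v\in L^2(M_1)$ there is $w\in L^2(M_2)$ with $\|w\|\le\|v\|$ such that $L_1+v$ and $L_2+w$ have the same spectrum.
\end{thmB}

\begin{thmC}
Let $M_1,M_2$ be both closed or both planar. Let $C_0\ge0$, with $C_0=0$ in the planar case. Assume that for every $v\in C_c^\infty(M_1)$ there is $w\in L^2(M_2)$ with $\|w\|^2\le\|v\|^2+C_0$ such that $L_1+v$ and $L_2+w$ have the same spectrum. Then $M_1$ and $M_2$ are isometric.
\end{thmC}

On closed surfaces the condition on the norms is automatic for smooth potentials, which gives a result with no randomness in it.

\begin{corD}
Let $M_1,M_2$ be closed connected Riemannian surfaces. If every Schr\"odinger operator with smooth potential on $M_1$ is isospectral to one on $M_2$, then $M_1$ and $M_2$ are isometric.
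\end{corD}

Here is the idea behind Theorem B. White noise has formal density $\exp(-\|\xi\|^2/2)$, and $\|v\|^2$ is, up to a geometric constant, a heat invariant of $L+v$ \cite{Gil}. One should therefore be able to change the variance of the noise by reweighting with a function of the spectrum. Since $\|\xi\|=\infty$, we do this infinitesimally, by computing the covariance of a product of heat traces with one more trace at a very short time. We use the representation of such moments by intersection local times, as in \cite{Mat,GLP,DGL}. The order of magnitude of the covariance of two traces was found in \cite{DGL} for confined operators. What we need is the exact second term, which turns out to be the derivative with respect to the variance of the noise.

For Theorem C we take for $v$ a sum of deep wells which are optimal for Keller's inequality. This variational problem also governs the lower tail of the Anderson eigenvalues \cite{CvZ,HsL}. The bound on $\|w\|$ forces $w$ to be a sum of wells too. At moderate frequencies the wells act as point interactions \cite{AGHH}, and the spectrum reveals the lengths of the round trips between them, as in the trace formulas with diffractive orbits \cite{Hil}. A counting argument then tells which length belongs to which pair of wells.

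\medskip

Section \ref{SecTools} collects the tools. Theorem B is proved in Section \ref{SecNoise}. The wells are studied in Section \ref{SecWells} and their echoes in Section \ref{SecEcho}. Section \ref{SecGeom} contains the proofs of Theorem C, Theorem A and Corollary D. Two technical lemmas are proved in Appendices \ref{AppLoops} and \ref{AppRes}.

\section{Tools for the analysis}\label{SecTools}

Potentials are real, and the positive constants $c,C$ may change from line to line. We set $\widetilde M=M$ in the closed case. In the planar case $\widetilde M$ is a large flat torus containing $\overline M$, and functions on $M$ are extended by zero. We write $d$ for the distance, which is the Euclidean one between points of a planar drum. We write $\delta(x)$ for the distance from $x$ to the complement of $M$, with $\delta=\infty$ in the closed case. Finally $\Theta(x,y)$ is the density of the volume at $y$ in normal coordinates centered at $x$.

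\medskip

$\rhd$ \textit{Heat kernels.} Let $p_t$ be the kernel of $e^{t\Delta}$ on $\widetilde M$, and $p_t^M$ the kernel on $M$. For bounded times,
\begin{equation}\label{EqDiag}
p_t(x,x)=\frac1{4\pi t}+h_x(t),\qquad h_x(0)=\frac{\kappa(x)}{12\pi},
\end{equation}
with $h_x$ Lipschitz uniformly in $x$. With $s*t:=st/(s+t)$ we also have
\begin{equation}\label{EqProd}
\Big|p_s(x,y)p_t(x,y)-\frac{p_{s*t}(x,y)}{4\pi(s+t)}\Big|\le C\,p_{2(s*t)}(x,y).
\end{equation}
Indeed the left side vanishes for $g_t=(4\pi t)^{-1}e^{-d^2/4t}$, while the heat kernel expansion and the Gaussian bounds give $|p_t-g_t|\le Ce^{-d^2/5t}\le Ct\,p_{2t}$. In the planar case there is $a>1/2$ such that
\begin{equation}\label{EqBdry}
p_t^M(x,x)\le C_t\,\delta(x)^{2a},\qquad t\,(p_t-p_t^M)(x,x)\le Ce^{-c\delta(x)^2/t}.
\end{equation}
The first bound holds because exterior cones of aperture $\theta$ bound the survival probability of Brownian motion by $C_t\delta^a$, with $a=\pi/(2\pi-\theta)$.

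\medskip

$\rhd$ \textit{The Anderson operator.} Let $\xi$ be a white noise on $\widetilde M$, let $\xi_\eps=e^{\eps\Delta}\xi$, and let $c_\eps=\frac1{4\pi}\log\frac1\eps+\mathsf a$ with an arbitrary $\mathsf a\in\R$. For $\beta\in[0,1]$ set
\[
H_{\beta,\eps}:=-\Delta+\beta\xi_\eps+\beta^2c_\eps+(1-\beta^2)\kappa/3 .
\]
Its limit $H_\beta$ interpolates between $H_0=L$ and $H_1=H$. We recall the construction by the exponential transform \cite{HL,MvZ,MO}. Let $X_\eps=-(1-\Delta)^{-1}\xi_\eps$ and $Z_\eps=|\nabla X_\eps|^2-c_\eps$. The pair $(X_\eps,Z_\eps)$ converges in probability to a limit $(X,Z)$ in $C^{3/4}\times C^{-1/4}$. The usual second moment proof applies on a closed surface, since the covariance of $\nabla X$ has a logarithmic singularity and $\E Z_\eps$ converges uniformly by the heat kernel expansion. For $\phi\in H^1_0(M)$ and $w\in L^2$, the quadratic form of $H_{\beta,\eps}+w$ at $e^{\beta X_\eps}\phi$ is
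\[
\int e^{2\beta X_\eps}\Big(|\nabla\phi|^2+\big(w+(1-\beta^2)\kappa/3\big)\phi^2\Big)-\big\langle e^{2\beta X_\eps}(\beta X_\eps+\beta^2Z_\eps),\phi^2\big\rangle .
\]
The same expression with $(X,Z)$ defines $H_\beta+w$. We have
\[
|\langle f,\phi^2\rangle|\le C\min\big(\|f\|_{C^{-1/4}},\|f\|\big)\,\|\phi\|_{H^1}\|\phi\|,\qquad |\langle f,\phi^2\rangle|\le C\|f\|_{H^{-1/2}}\|\phi\|^2_{H^1}.
\]
Fix a sequence $\eps_l\to0$ along which $(X_\eps,Z_\eps)$ converges almost surely, and call a realization $\xi$ \emph{good} if it converges. The min-max principle gives the following facts.

\begin{proposition}\label{PropOp}
Let $\xi$ be good and $w\in L^2$.
\begin{enumerate}
\item[(i)] The eigenvalues and the heat traces of $H_{\beta,\eps_l}(\xi)+e^{\eps_l\Delta}w$ converge to those of $H_\beta(\xi)+w$.
\item[(ii)] For each $j$ we have $\lambda_j(H_\beta(\xi)+w)-\lambda_j(L+w)\to0$ as $\beta\to0$, uniformly for bounded $(X,Z)$ and $w$.
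\item[(iii)] The map $w\mapsto\lambda_j(L+w)$ is continuous along weakly convergent sequences of $L^2$.
\end{enumerate}
\end{proposition}

We define the spectrum of $H_\beta$, as a Borel function of the noise, by the limit along $\eps_l$ wherever it exists. By (i), its value at $\xi+w/\beta$ is the spectrum of $H_\beta(\xi)+w$, for every good $\xi$ and every $w\in L^2$.

\medskip

$\rhd$ \textit{Optimal wells.} Let $Q$ be the positive radial solution in $H^1(\R^2)$ of $-\Delta Q+Q=Q^3$. It is smooth and strictly decreasing, it satisfies $ce^{-3r/2}\le Q(r)\le Ce^{-r}$, and $Q'$ decays exponentially. It is the ground state of $-\Delta-Q^2$, with eigenvalue $-1$. On $\R^2$ or on a drum, set
\[
q_{K,y}:=K^2Q\big(Kd(y,\cdot)\big)^2,\qquad \mathfrak c:=\int_{\R^2}Q^4 .
\]
The next statement is the stability theorem of Carlen, Frank and Lieb for Keller's inequality \cite[Theorems 2.1 and 2.2, with $\gamma=1$, $d=2$]{CFL}.

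\begin{theorem}\label{ThmKeller}
There is $c>0$ such that, if $V\in L^2(\R^2)$ and $-\Delta+V$ has lowest eigenvalue $-E<0$, then
\[
\|V\|^2-\mathfrak cE\ \ge\ c\inf_{K>0,\,y\in\R^2}\|V+q_{K,y}\|^2 .
\]
\end{theorem}

We also need that the optimal well has no resonance at zero energy. Let $A_0$ be the Hilbert--Schmidt operator on $L^2(\R^2)$ with kernel $-\frac1{2\pi}Q(\zeta)\log|\zeta-\zeta'|\,Q(\zeta')$, and let $\Pi$ be the orthogonal projection on $Q^\perp$. The following lemma is proved in Appendix \ref{AppRes}.

\begin{lemma}\label{LemRes}
The operator $1-\Pi A_0\Pi$ is invertible.
\end{lemma}

\section{Changing the strength of the noise}\label{SecNoise}

In this section we show that the law of the spectrum of $H_1$ determines that of every $H_\beta$, and we deduce Theorem B by letting $\beta$ go to $0$.

\subsection{Moments of the heat trace}

Let $\mu_{t,x}$ be the Brownian bridge measure on $\widetilde M$ from $x$ to $x$ in time $t$, with mass $p_t(x,x)$. The measure $\mu_t=\int\mu_{t,x}\,dx$ is invariant under rotations of the time circle, and its mass is of order $1/t$ for $t\le1$. For $\bt=(t_1,\dots,t_k)$ set
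\[
\mu_\bt=\mu_{t_1}\otimes\dots\otimes\mu_{t_k},\qquad T=\sum t_i,\qquad |\bt|=\sum\sqrt{t_i}.
\]
A bar over a measure denotes its normalization. Let $\ell$ be the total occupation measure of the family of loops $\omega$. Primes refer to one additional loop $\omega'$, of duration $t$. Set
\[
\gamma_\eps=\frac12\iint p_{2\eps}\,d\ell\,d\ell-c_\eps T,\qquad \alpha_\eps=\iint p_{2\eps}\,d\ell\,d\ell',
\]
so that $\gamma_\eps(\omega,\omega')=\gamma_\eps+\gamma'_\eps+\alpha_\eps$. The next lemma is proved in Appendix \ref{AppLoops}.

\begin{lemma}\label{LemLoops}
As $\eps\to0$, the variables $\gamma_\eps$ and $\alpha_\eps$ converge in every $L^q$, $q<\infty$, to limits $\gamma$ and $\alpha$. For $|\bt|\le1$, $t\le 1$, $\eps\le1$ and $q\ge1$,
\[
\|\gamma_\eps\|_{L^q(\bar\mu_\bt)}\le Cq|\bt|,\qquad \|\alpha\|_{L^q(\bar\mu_\bt\otimes\bar\mu_t)}+\|\gamma'\|_{L^q(\bar\mu_t)}\le C_{q,\bt}\,t^{5/6},
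\]
where $C$ does not depend on the number of loops.
\end{lemma}

Thus for each $A$ we have $\int e^{A|\gamma_\eps|}d\bar\mu_\bt\le2$ when $|\bt|$ is small enough. The relation $\alpha=\gamma(\omega,\omega')-\gamma-\gamma'$ then gives exponential moments for $\alpha$. We fix $\tau_0>0$ small enough for the finitely many exponents used below, and we always assume $|\bt|<\tau_0$. Define
\[
\hat\gamma=\gamma+\ell(\kappa)/3,\qquad m_\bt(b)=\int\one_{\omega\subset M}\,e^{b\hat\gamma-\ell(\kappa)/3}\,d\mu_\bt .
\]
This function is holomorphic near the disc $|b|\le2$, and
\begin{equation}\label{EqFK}
\E\prod_{i=1}^k\Tr e^{-t_iH_\beta}=m_\bt(\beta^2).
\end{equation}
Indeed, for $\eps>0$ the analogous identity follows from the Feynman--Kac formula and a Gaussian integration. Applied to $(\bt,\bt)$, it bounds the second moment of the product uniformly in $\eps$, so we can pass to the limit with Proposition \ref{PropOp}(i).

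\subsection{Adding a short loop}

The point of the next identity is that its coefficients depend neither on $M$ nor on $\mathsf a$.

\begin{proposition}\label{PropWard}
For fixed $\bt$, as $t\to0$ and uniformly in $|b|\le2$,
\[
m_{(\bt,t)}(b)-m_\bt(b)\,m_t(b)=\frac{bT}{4\pi}\,m_\bt(b)+\frac{tb^2}{4\pi}\Big(\partial_bm_\bt(b)+\frac T{2\pi}m_\bt(b)\Big)+o(t).
\]
\end{proposition}

\begin{proof}
Set $F=\one_{\omega\subset M}e^{b\hat\gamma-\ell(\kappa)/3}$ and $\Xi=b\gamma'+\frac{b-1}3\ell'(\kappa)$. The left side equals
\begin{equation}\label{EqCov}
\iint F\,\one_{\omega'\subset M}\,e^\Xi\,(e^{b\alpha}-1)\,d\mu_t\,d\mu_\bt .
\end{equation}

\textit{Step 1 -- The boundary.} In the planar case we first remove the indicator of $\omega'\subset M$. By \eqref{EqBdry}, the mean occupation density of $\one_{\omega\subset M}\mu_\bt$ is at most $C\delta^{2a}$, and that of $\one_{\omega'\not\subset M}\mu_t$ is at most $Ce^{-c\delta^2/t}$. Hence
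\[
\iint\alpha\,\one_{\omega\subset M}\one_{\omega'\not\subset M}\,d\mu_t\,d\mu_\bt\le C\int_M\delta^{2a}e^{-c\delta^2/t}\le Ct^{a+1/2}.
\]
We have $|Fe^\Xi(e^{b\alpha}-1)|\le C\alpha\,e^{2(|\gamma|+|\gamma'|+\alpha)}$. Apply H\"older's inequality with exponent $q$ for the measure $\alpha\,d\mu_t\,d\mu_\bt$. It shows that removing the indicator changes \eqref{EqCov} by at most $Ct^{(a+1/2)(1-1/q)}t^{-1/q}$. Since $a>1/2$, this is $o(t)$ for a large $q$ which depends only on $M$.

\textit{Step 2 -- Taylor expansion.} We have
\[
e^\Xi(e^{b\alpha}-1)=b\alpha(1+\Xi)+\tfrac12b^2\alpha^2+O\big((\alpha+|\Xi|)^3e^{2\alpha+|\Xi|}\big).
\]
By Lemma \ref{LemLoops}, the remainder contributes $O(t^{-1}t^{5/2})=o(t)$.

\textit{Step 3 -- Four integrals.} We now integrate in $\omega'$, with errors measured in $L^2(\mu_\bt)$. With $f=e^{2\eps\Delta}\ell$ we have $\alpha_\eps=\ell'(f)$. For a rotation invariant functional $\Psi$,
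\[
\int\alpha_\eps\Psi\,d\mu_t=t\int f(x)\Big(\int\Psi\,d\mu_{t,x}\Big)dx .
\]
Taking $\Psi=1$ and $\Psi=\ell'(\kappa)$, and letting $\eps\to0$, we get from \eqref{EqDiag}
\begin{equation}\label{EqI12}
\int\alpha\,d\mu_t=\frac T{4\pi}+\frac{t\,\ell(\kappa)}{12\pi}+o(t),\qquad \int\alpha\,\ell'(\kappa)\,d\mu_t=\frac{t\,\ell(\kappa)}{4\pi}+o(t).
\end{equation}
Next we take $\Psi=\gamma'_\eps$. By \eqref{EqProd} and the semigroup property,
\[
\int\gamma'_\eps\,d\mu_{t,x}=\int_0^t\frac{(t-u)\,p_{t-u+u*(2\eps)}(x,x)}{4\pi(u+2\eps)}\,du-c_\eps t\,p_t(x,x)+O(t),
\]
uniformly in $\eps$ and $x$. Insert \eqref{EqDiag}. The part without $h_x$ converges to $\frac{\log(t/2)}{16\pi^2}-\frac{\mathsf a}{4\pi}$ as $\eps\to0$. In the other part we may replace the argument of $h_x$ by $t$, with an error $O(t^2)$. The divergences in $\eps$ then cancel and leave $O(t\log(1/t))$. Therefore
\begin{equation}\label{EqI3}
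\int\alpha\gamma'\,d\mu_t=tT\Big(\frac{\log(t/2)}{16\pi^2}-\frac{\mathsf a}{4\pi}\Big)+o(t).
\end{equation}
Finally, with $s^*=s(t-s)/t$, the estimate \eqref{EqProd} gives
\[
\int\alpha_\eps^2\,d\mu_t=t\int_0^t\!\iint f(x)f(y)\,p_sp_{t-s}\,dx\,dy\,ds=\frac1{4\pi}\int_0^t\langle f,e^{s^*\Delta}f\rangle\,ds+O\Big(t\int_0^t\langle f,e^{2s^*\Delta}f\rangle\,ds\Big).
\]
Let $\eps\to0$ and use $\langle\ell,e^{u\Delta}\ell\rangle=2\gamma_{u/2}+2c_{u/2}T$. The error term is $O(t^2\log(1/t))$. Since $\gamma_u\to\gamma$ in $L^2$ and $\int_0^t\log(2/s^*)\,ds=t(\log(2/t)+2)$, we obtain
\begin{equation}\label{EqI4}
\int\alpha^2\,d\mu_t=\frac{t\gamma}{2\pi}+tT\Big(\frac{\log(2/t)+2}{8\pi^2}+\frac{\mathsf a}{2\pi}\Big)+o(t).
\end{equation}
When we add \eqref{EqI12}, \eqref{EqI3} and \eqref{EqI4} with their coefficients, the logarithms and the constant $\mathsf a$ cancel:
\[
\int\Big(b\alpha(1+\Xi)+\tfrac12b^2\alpha^2\Big)d\mu_t=\frac{bT}{4\pi}+\frac{tb^2}{4\pi}\Big(\hat\gamma+\frac T{2\pi}\Big)+o(t).
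\]
It remains to multiply by $F$ and integrate.
\end{proof}

\begin{theorem}\label{ThmFlow}
If the spectra of the Anderson operators of two drums have the same law, then so do the spectra of their operators $H_\beta$, for every $\beta\in(0,1]$.
\end{theorem}

\begin{proof}
Let $D_\bt=m^{(1)}_\bt-m^{(2)}_\bt$, where the superscript indicates the drum. All the $D_\bt$ vanish at $b=1$ by \eqref{EqFK}. Suppose that they all vanish there to order at least $j\ge1$. Then so does
\[
\frac{4\pi}t\Big(D_{(\bt,t)}-D_\bt\,m_t^{(1)}-m_\bt^{(2)}D_t-\frac{bT}{4\pi}D_\bt\Big).
\]
By Proposition \ref{PropWard}, this function converges uniformly on the disc to $b^2(\partial_bD_\bt+\frac T{2\pi}D_\bt)$ as $t\to0$. Hence $\partial_bD_\bt$ vanishes to order $j$ and $D_\bt$ to order $j+1$. By induction $D_\bt\equiv0$.

Let $N$ be the counting measure of the spectrum of $H_\beta$. By \eqref{EqFK}, the Laplace transform of $\E N^{\otimes k}$ is the same for both drums on an open set, so these measures agree. Let $f\ge0$ be continuous with compact support. Then $N(f)\le C_f\Tr e^{-tH_\beta}$ for $t\le1$. Choosing $t=(\tau_0/2k)^2$ gives
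\[
\E N(f)^k\le 2(C/t)^k\le(Ck^2)^k .
\]
This is enough for Carleman's condition on the half-line, so $N(f)$ has the same law for both drums. The laws of the variables $N(f)$ determine the Laplace functional of $N$, hence its law.
\end{proof}

\subsection{Proof of Theorem B}

Let $\Phi$ be the standard normal distribution function, and let $\mathcal G$ be a Borel set of realizations of the noise with $\PP(\mathcal G)>1/2$. For $h\in L^2$ and $\rho\ge0$,
\begin{equation}\label{EqBorell}
\PP(\mathcal G+h)>\Phi(-\|h\|),\qquad \PP_*\big(\mathcal G+\{\|h'\|\le\rho\}\big)>\Phi(\rho),
\end{equation}
where $\PP_*$ is the inner probability. The first inequality follows from the Cameron--Martin formula and the Neyman--Pearson lemma. The second one is Borell's inequality \cite{Bor}.

On each drum choose such a set $\mathcal G_i$, made of good realizations with $(X,Z)$ bounded. Fix $v\in L^2(M_1)$ and $J\ge1$. Let $\mathcal A$ be the set of sequences such that $|\lambda_j-\lambda_j(L_1+v)|<1/J$ for $j\le J$. For small $\beta$, Proposition \ref{PropOp} shows that the spectrum of $H_\beta$ on $M_1$ lies in $\mathcal A$ when the noise is in $\mathcal G_1+v/\beta$. It thus lies in $\mathcal A$ with probability larger than $\Phi(-\|v\|/\beta)$.

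By Theorem \ref{ThmFlow} the same is true on $M_2$. By \eqref{EqBorell}, the corresponding event meets $\mathcal G_2+\{\|h'\|\le\|v\|/\beta\}$. So there are $\xi\in\mathcal G_2$ and $w_J$, with $\|w_J\|\le\|v\|$, such that the spectrum of $H_\beta(\xi)+w_J$ lies in $\mathcal A$. If $\beta$ is small enough, Proposition \ref{PropOp}(ii) gives
\[
|\lambda_j(L_2+w_J)-\lambda_j(L_1+v)|<2/J\qquad(j\le J).
\]
By Proposition \ref{PropOp}(iii), a weak limit point $w$ of $(w_J)$ has the required properties. \qed

\section{Deep wells}\label{SecWells}

In this section and the next one we work under the assumptions of Theorem C. We fix a finite set $\cX=\{x_1,\dots,x_n\}\subset M_1$ and let $K\to\infty$. Constants may depend on $\cX$ but not on $K$.

\subsection{Wells on the first drum}

For a function $f$ of $d=d(x_j,\cdot)$, and with $\Theta=\Theta(x_j,\cdot)$, one has near $x_j$
\[
\Delta(\Theta^{-1/2}f)=\Theta^{-1/2}(f''+f'/d)+f\,\Delta\Theta^{-1/2}.
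\]
So $\phi_j=K\Theta^{-1/2}Q(Kd)$ solves $(L_1+V_j-q_{K,x_j})\phi_j=-K^2\phi_j$ near $x_j$, where $V_j=\Theta^{1/2}\Delta\Theta^{-1/2}-\kappa/3$. The function $V_j$ is smooth and independent of $K$, and it vanishes in the planar case. Take fixed cutoffs $0\le\chi_j\le1$, equal to $1$ near $x_j$ and with small disjoint supports, and set
\[
v=\sum_j\chi_j\,(V_j-q_{K,x_j}).
\]

\begin{lemma}\label{LemV}
We have $\|v\|^2\le n\mathfrak cK^2+C$, with $C=0$ in the planar case. The $n$ lowest eigenvalues of $L_1+v$ are $-K^2+O(e^{-cK})$.
\end{lemma}

\begin{proof}
The first claim follows from $\Theta=1+O(d^2)$ and $\int q_{K,x_j}=O(1)$. Cutting off the $\phi_j$ gives $n$ quasimodes with disjoint supports and errors $O(e^{-cK})$. So there are at least $n$ eigenvalues in a window $-K^2+O(e^{-cK})$.

Now apply the IMS localization formula with the balls $B(x_j,K^{-1/2})$. The localization error is $O(K)$. The metric on these balls is Euclidean up to a factor $1+O(1/K)$, and the potential is bounded outside the concentric balls of half the radius. Since the ground state of $-\Delta-Q^2$ is simple and isolated, we get $\lambda_n(L_1+v)\ge-(1-c)K^2$. The eigenvalues in the window are therefore the $n$ lowest ones.
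\end{proof}

\subsection{Wells on the second drum}

Let $w$ be the potential associated with $v$ by the assumption of Theorem C. We first separate the $n$ lowest states of $L_2+w$. The next lemma is a form of the higher order Cheeger inequality of Lee, Oveis Gharan and Trevisan \cite{LOT}, see also Miclo \cite{Mic}, and its proof uses their spectral embedding.

\begin{lemma}\label{LemCheeger}
Let $W\in L^2(M)$, and let $u_0>0$ and $\lambda_j$ be the ground state and the eigenvalues of $-\Delta+W$. There are normalized functions $\psi_1,\dots,\psi_n\in H_0^1(M)$, with $\psi_i\psi_j=0$ for $i\ne j$, such that
\[
\big\langle\psi_j,(-\Delta+W-\lambda_0)\psi_j\big\rangle=\int u_0^2\,|\nabla(\psi_j/u_0)|^2\le C_n(\lambda_{n-1}-\lambda_0).
\]
\end{lemma}

\begin{proof}
The equality is the ground state representation, which holds on all of $H_0^1$. Let $\mathbf u=(u_0,\dots,u_{n-1})$ be the vector of the first real orthonormal eigenfunctions. Let $\sigma$ be the image of the measure $|\mathbf u|^2dx$ on the unit sphere of $\R^n$ under $\mathbf u/|\mathbf u|$. It has mass $n$, and $\int\langle\theta,e\rangle^2d\sigma=1$ for every unit vector $e$. Hence the set $S_e=\{\langle\theta,e\rangle^2\ge1/(2n)\}$ has mass at least $1/2$.

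Set $\rho=\frac14(2n)^{-1/2}$. Given $\theta_1,\dots,\theta_{j-1}$, take $e$ orthogonal to them. By a covering argument there is $\theta_j\in S_e$ such that the cap of radius $\rho$ around $\theta_j$ has mass at least $c_n$. The points $\theta_1,\dots,\theta_n$ are $4\rho$-separated. The functions
\[
\Psi_j(x)=\big(2\rho|x|-\big|x-|x|\theta_j\big|\big)_+
\]
are Lipschitz and homogeneous of degree one, and their pairwise products vanish. We have $\|\Psi_j(\mathbf u)\|^2\ge\rho^2c_n$ and $\Psi_j(\mathbf u)/u_0=\Psi_j(\mathbf u/u_0)$. Since $\int u_0^2|\nabla(u_i/u_0)|^2=\lambda_i-\lambda_0$, it remains to normalize the $\Psi_j(\mathbf u)$.
\end{proof}

Set $e_K=\log^2K$ in the closed case, and $e_K=e^{-cK}$ with a small $c$ in the planar case.

\begin{proposition}\label{PropWells}
For large $K$ there are points $y_1,\dots,y_n\in M_2$, depending on $K$, such that
\[
\Big\|w+\sum_jq_{K,y_j}\Big\|^2\le Ce_K,\qquad \delta(y_j)\ge c,\qquad d(y_i,y_j)\ge c\quad(i\neq j).
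\]
\end{proposition}

\begin{proof}
Apply Lemma \ref{LemCheeger} to $L_2+w$. Set $\Omega_j=\{\psi_j\ne0\}$ and $w_j=w\one_{\Omega_j}$. The sets $\Omega_j$ are disjoint, and by Lemma \ref{LemV} the energy of $\psi_j$ for $L_2+w_j$ is at most $-K^2+Ce^{-cK}$.

\textit{Step 1 -- Localization in the closed case.} Let $u$ be the normalized ground state of $-\Delta+w_j$, with eigenvalue $-E\le-K^2+C$. Cover $M_2$ by balls of radius $1/K$ with bounded overlap. Let $\mathcal B$ be the union of those on which the $L^2$ norm of $w$ exceeds $c_0K$. Their number is bounded, since $\|w\|\le CK$. If $c_0$ is small, the Sobolev inequality on the other balls gives
\[
\langle\phi,(-\Delta+w_j+E)\phi\rangle\ge\tfrac12K^2\|\phi\|^2\qquad\text{when $\phi$ vanishes on }\mathcal B .
\]
In particular $\mathcal B\neq\emptyset$. For Lipschitz $g$ we have
\begin{equation}\label{EqAgmon}
\langle gu,(-\Delta+w_j+E)gu\rangle=\int|\nabla g|^2u^2 .
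\end{equation}
The choice $g=e^{Kd(\cdot,\mathcal B)/2}-1$ gives $2\|gu\|^2\le\|(g+1)u\|^2$, whence $\int e^{Kd(\cdot,\mathcal B)}u^2\le C$.

Let $\rho=3K^{-1}\log K$. The $2\rho$-neighborhood of $\mathcal B$ has a bounded number of components, each of diameter $O(\rho)$. Take $g=\min(1,2-d(\cdot,\mathcal B)/\rho)$ on one of them and $g=0$ elsewhere. For a suitable component $\|gu\|\ge c$, and the right side of \eqref{EqAgmon} is $O(1/K)$. So $\phi=gu$ is supported in a ball $B_j$ of radius $C\rho$ and has Rayleigh quotient at most $-K^2+C$. The Gagliardo--Nirenberg inequality then gives $\int(|\nabla\phi|^2+|w_j|\phi^2)\le CK^2\|\phi\|^2$.

Let $\tilde w_j\in L^2(\R^2)$ be $w_j\one_{B_j}$ read in normal coordinates. The metric is Euclidean up to a factor $1+O(\rho^2)$, and $K^2\rho^2\le Ce_K$. Hence $-\Delta+\tilde w_j$ has an eigenvalue below $-K^2+Ce_K$, and $\|\tilde w_j\|^2=\|w_j\one_{B_j}\|^2+O(e_K)$. In the planar case these two properties hold with $\tilde w_j=w_j$ and $B_j=\R^2$.

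\textit{Step 2 -- Shape of the wells.} Theorem \ref{ThmKeller} gives $\|\tilde w_j\|^2\ge\mathfrak cK^2-Ce_K$ for each $j$, while $\|w\|^2\le n\mathfrak cK^2+Ce_K$. Hence $\|\tilde w_j\|^2=\mathfrak cK^2+O(e_K)$, and the part of $w$ outside $\bigcup(\Omega_j\cap B_j)$ has squared norm $O(e_K)$. The same theorem now provides $K_j$ and $y_j$ with $\|\tilde w_j+q_{K_j,y_j}\|^2\le Ce_K$. Comparing norms gives $|K_j-K|\le Ce_K^{1/2}$, so we may replace $K_j$ by $K$. In the closed case $y_j$ is within $O(\rho)$ of $B_j$, and going back to $M_2$ changes $q_{K,y_j}$ by $o(1)$ in $L^2$. In both cases
\begin{equation}\label{EqEach}
\|w_j+q_{K,y_j}\|^2\le Ce_K ,
\end{equation}
and the first claim follows.

In the planar case \eqref{EqEach} holds in $L^2(\R^2)$, and $w_j$ vanishes outside $M_2$. The complement of $M_2$ contains a set of area $cK^{-2}$ within distance $\delta(y_j)+1/K$ of $y_j$. So $cK^2e^{-6K\delta(y_j)}\le Ce^{-cK}$, which gives $\delta(y_j)\ge c$.

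\textit{Step 3 -- Separation.} Let $i\ne j$ and suppose that $d=d(y_i,y_j)$ is small. By \eqref{EqEach} and the bound on the energy of $\psi_j$, we have $\int q_{K,y_j}\psi_j^2\ge K^2/2$. So the ball $B=B(y_j,d+R/K)$ satisfies $\int_B\psi_j^2\ge c$ for a large fixed $R$. By \eqref{EqEach} again, $\Omega_i$ covers at least half of $B(y_i,1/K)$. Thus $f=\psi_j/u_0$ vanishes on a subset of $B$ of area $cK^{-2}$, and Poincar\'e's inequality gives $\int_Bf^2\le CK^2\int_B|\nabla f|^2$.

Since $\|w\|\le CK$, Harnack's inequality holds for $u_0$ on balls of radius $1/K$ with a uniform constant. Along a chain of such balls we get $\sup_Bu_0\le Ce^{CKd}\inf_Bu_0$. Therefore
\[
c\le\int_Bu_0^2f^2\le CK^2e^{CKd}\int u_0^2|\nabla f|^2\le CK^2e^{CKd}e^{-cK},
\]
and $d\ge c$.
\end{proof}

\section{Echoes between the wells}\label{SecEcho}

We now compare the positions of the wells on the two drums. For $V\in L^2(M)$ let $G_z^V=(-\Delta+V-z)^{-1}$, let $G_z=G_z^0$, and set
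\[
\cT_V(z):=\Tr(G_z^V-G_z)=-\Tr(G_z^VVG_z).
\]
The trace exists since $G_z^V$ and $VG_z$ are Hilbert--Schmidt. This function tends to $0$ as $z\to-\infty$, and its derivative is $\Tr(G_z^V)^2-\Tr G_z^2$. Let $w_0$ be the potential associated with $v=0$, so that $w_0=0$ in the planar case. The isospectrality assumption gives
\begin{equation}\label{EqIso}
\cT^{(1)}_{\kappa/3+v}-\cT^{(1)}_{\kappa/3}=\cT^{(2)}_{\kappa/3+w}-\cT^{(2)}_{\kappa/3+w_0}.
\end{equation}
By Section \ref{SecWells}, each of the four potentials in \eqref{EqIso} has the form
\begin{equation}\label{EqForm}
V=U-\sum_{j=1}^nq_{K,y_j}\one_{B(y_j,K^{-1/2})},
\end{equation}
where $n=0$ is allowed. The points $y_j$ stay away from each other and from the boundary. The remainder satisfies $\|U\|\le C\log K$ in the closed case and $\|U\|\le1/K$ in the planar case. We study such a potential on a drum $M$.

\subsection{Reduction to point interactions}

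Define an $n\times n$ matrix $\bG(z)$ by $\bG_{ij}=G_z^U(y_i,y_j)$ for $i\ne j$ and
\[
\bG_{ii}=\frac{\log K}{2\pi}+\mathfrak a+\lim_{x\to y_i}\Big(G_z^U(x,y_i)+\frac1{2\pi}\log d(x,y_i)\Big),
\]
where $\mathfrak a$ is an absolute constant fixed in the next proof.

\begin{lemma}\label{LemPoint}
Uniformly over the $z$ such that $|z|\le(\log K)^C$ and the operator norms of $G_z^U$ and $\bG(z)^{-1}$ are at most $C$, we have
\[
\cT_V(z)=\cT_U(z)-\Tr\big(\bG^{-1}\partial_z\bG\big)+O(K^{-1/5}).
\]
\end{lemma}

\begin{proof}
Let $P$ stand for a power of $\log K$. We use the resolvent identity
\[
G_z^U=G_{-1}+G_{-1}(z+1-U)G_z^U .
\]
The quadratic form bound shows that $G_z^U$ maps $L^2$ to $H^1$ with norm at most $P$. The kernel of $G_{-1}$ has a logarithmic singularity, so the identity gives first $\|G_z^U(\cdot,y)\|\le P$ and then $\|G_z^U(\cdot,y)\|_{L^4}\le P$, uniformly in $y$. Away from the boundary, $x\mapsto G_{-1}(x,\cdot)$ is $\frac12$-H\"older with values in $L^4$. Using the identity once more, and the symmetry of the kernels, we find that $G_z^U+\frac1{2\pi}\log d$ and the kernel of $(G_z^U)^2$ are $\frac12$-H\"older near each pair $(y_i,y_j)$, with norm at most $P$.

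Define $B:L^2(M)\to L^2(\R^2)^n$ by
\[
(Bf)_j(\zeta)=\one_{|\zeta|<\sqrt K}\,Q(\zeta)\,\big(\Theta(y_j,\cdot)^{1/2}f\big)\big(\exp_{y_j}(\zeta/K)\big).
\]
Then $V=U-B^*B$. With $A=BG_z^UB^*$, the resolvent formula gives
\[
\cT_V-\cT_U=\Tr\big((1-A)^{-1}\partial_zA\big)
\]
as soon as $1-A$ is invertible. The H\"older bounds and the decay of $Q$ yield
\[
A=A_0\otimes I+|Q\rangle\langle Q|\otimes(\bG-\mathfrak aI)+\mathcal R,\qquad \partial_zA=|Q\rangle\langle Q|\otimes\partial_z\bG+\mathcal R',
\]
with $\|\mathcal R\|_{\rm HS}+\|\mathcal R'\|_{\rm HS}+|\Tr\mathcal R'|\le K^{-1/4}$ and $\|\partial_z\bG\|\le P$. The trace of $\mathcal R'$ is computed here as the integral of its kernel on the diagonal.

Let $N=1-A+\mathcal R$. By Lemma \ref{LemRes}, the block of $N$ on $(Q^\perp)^n$ is invertible. Its Schur complement is $s_0I-\|Q\|^2(\bG-\mathfrak aI)$ for an absolute constant $s_0$. We choose $\mathfrak a$ so that this is $-\|Q\|^2\bG$. Then $N$ is invertible, $N^{-1}-1$ is bounded in Hilbert--Schmidt norm, and the matrix $\langle Q,N^{-1}Q\rangle$ equals $-\bG^{-1}$. Hence $1-A$ is invertible, and
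\[
\Tr\big((1-A)^{-1}\partial_zA\big)=\Tr\big(N^{-1}\partial_zA\big)+O(PK^{-1/4})=-\Tr(\bG^{-1}\partial_z\bG)+O(PK^{-1/4}).\qedhere
\]
\end{proof}

\subsection{Distance to the boundary}

From now on $K$ runs along a sequence for which the points of Proposition \ref{PropWells} converge. Their limits form a set $\cY$ of $n$ distinct points of $M_2$.

\begin{lemma}\label{LemBdry}
In the planar case, $\min_\cY\delta=\min_\cX\delta$.
\end{lemma}

\begin{proof}
Fix $z<0$. For a potential \eqref{EqForm} we have $\cT_U(z)=O(1/K)$ and $\bG=\frac{\log K}{2\pi}I+O(1)$. Lemma \ref{LemPoint} gives
\[
\cT_V(z)\log K=-2\pi\sum_j\int_0^\infty te^{tz}p_t^M(y_j,y_j)\,dt+o(1).
\]
By \eqref{EqIso} and the uniqueness of Laplace transforms, $\sum_\cX p_t^{M_1}(x,x)=\sum_\cY p_t^{M_2}(y,y)$ for all $t>0$. Schilder's theorem for Brownian bridges shows that, in a Lipschitz domain,
\[
\lim_{t\to0}t\log\Big(\frac1{4\pi t}-p_t^M(x,x)\Big)=-\delta(x)^2 .
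\]
The quantities in the logarithm are positive, and the claim follows.
\end{proof}

\subsection{Distances between the wells}

Fix $r_0>0$ and set $r=r_0/120$. In the closed case we take $2r_0$ smaller than both injectivity radii, and small enough that $|\Theta-1|\le1/4$ for $d\le r_0$. In the planar case $r_0$ is arbitrary. We consider the complex frequencies
\[
k=\Lambda s+i\eta,\qquad s\in[1,2],\qquad \Lambda=(\log K)^{100},\qquad \eta=\frac6{r_0}\log\Lambda .
\]
The imaginary part suppresses the paths longer than $r_0/2$. Let $\mathcal L_V(k)$ be the primitive of $-2k\,\cT_V(k^2)$ along this segment which vanishes at $s=1$. For $\chi\in C_c^\infty(1,2)$ set
\[
\mathcal E_V(t)=\Lambda(\log K)^2\int\chi(s)\,e^{-ikt}\,\mathcal L_V(k)\,s\,ds .
\]

\begin{proposition}\label{PropEcho}
Let $V$ be as in \eqref{EqForm}, with $\delta(y_j)>r_0$, and write $d_{ij}=d(y_i,y_j)$. For every $t_0>0$, uniformly in $t\in[t_0,2r]$,
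\[
\mathcal E_V(t)=-\frac{i\pi}2\sum_{i<j,\ d_{ij}\le2r}\frac1{d_{ij}\Theta(y_i,y_j)}\int\chi(s)\,e^{i\Lambda s(2d_{ij}-t)}\,ds+o(1).
\]
\end{proposition}

\begin{proof}
Write $G=G_{k^2}$. Since $\operatorname{Im}k^2\ge1$, all the resolvents at $k^2$ have norm at most $1$.

\textit{Step 1 -- The free kernel.} Let $F_k(d)=\frac i4H_0^{(1)}(kd)$, with $H_0^{(1)}$ the Hankel function. Let $\chi_0$ be a cutoff equal to $1$ on $[0,r_0/2]$ and supported in $[0,r_0)$. We claim that, uniformly for $x\in M$ and $\delta(y)>r_0$,
\begin{equation}\label{EqPara}
G(x,y)=\chi_0(d)\,\Theta^{-1/2}F_k(d)+O(\Lambda^{-3/2}).
\end{equation}
To see this, take the Hadamard parametrix with three terms \cite[Section 17.4]{Hor} and multiply it by $\chi_0$. Its first term is the one in \eqref{EqPara}, and the other two are $O(\Lambda^{-3/2})$. It inverts $-\Delta-k^2$ up to a kernel of size $O(\Lambda^{-5/2}+\Lambda^{1/2}e^{-\eta r_0/2})=O(\Lambda^{-5/2})$. The resolvent identity gives $\|G(x,\cdot)\|\le C\Lambda$, and \eqref{EqPara} follows.

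The standard expansions of the Hankel function give $F_k(d)^2=e^{2ikd}f(k,d)$ with
\begin{equation}\label{EqSymb}
|\partial_s^mf|\le C_m\min\big((\Lambda d)^{-1/2},(\Lambda d)^{-1}\big),\qquad f=\frac i{8\pi kd}\Big(1+O\Big(\frac1{\Lambda d}\Big)\Big)\quad\text{for }\Lambda d\ge1 .
\end{equation}
The limit of $G+\frac1{2\pi}\log d$ on the diagonal is $-\frac1{2\pi}\log k+\text{const}+O(\Lambda^{-3/2})$.

\textit{Step 2 -- The Born series.} In the planar case $\|U\|\le1/K$, so $\cT_U$ and the kernel of $G^U-G$ are $O(K^{-1/2})$. We may then set $U=0$ in the formulas below. In the closed case $\|U\|\le C\Lambda^{0.01}$, and \eqref{EqPara} gives
\[
\|G(x,\cdot)\|\le C\Lambda^{-1/2},\qquad \|G(x,\cdot)\|_{L^4}\le C\Lambda^{-1/2}(\log\Lambda)^{1/4}.
\]
So $\|UG\|_{\rm HS}\le C\Lambda^{-0.49}$, and the kernel of $GUG$ is $O(\Lambda^{-0.98})$. Each further factor $GU$ gains $C\Lambda^{-0.49}$ in the uniform norm. Thus $G^U=G-GUG+O(\Lambda^{-1.4})$ pointwise. Integrating the Born series of $\cT_U$ gives
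\[
\mathcal L_U=\text{const}-\frac{\log k}{2\pi}\int U-\frac12\Tr(UG)^2+O(\Lambda^{-1.4}).
\]
Moreover $\bG=\mathfrak gI+S$, where $\mathfrak g=\frac1{2\pi}\log(K/k)+\text{const}$ and
\[
S_{ii}=-\int U(x)G(x,y_i)^2dx+O(\Lambda^{-1.4}),\qquad S_{ij}=G(y_i,y_j)+O(\Lambda^{-0.98})=O(\Lambda^{-1/2})\quad(i\ne j).
\]
Lemma \ref{LemPoint} applies and gives $\mathcal L_V=\mathcal L_U+\log\det\bG+\text{const}+O(K^{-1/6})$. We expand the determinant to second order in $S$ and obtain
\begin{align*}
\mathcal L_V={}&\Big[\text{const}-\frac{\log k}{2\pi}\int U+n\log\mathfrak g\Big]-\frac12\iint U(x)U(y)G(x,y)^2dx\,dy\\
&-\mathfrak g^{-1}\sum_i\int U(x)G(x,y_i)^2dx-\mathfrak g^{-2}\sum_{i<j}G(y_i,y_j)^2+O(\Lambda^{-1.4}).
\end{align*}
By \eqref{EqPara} we may replace $G^2$ by $\chi_0^2\Theta^{-1}F_k^2$ throughout. The constant is $O(\Lambda)$, since $\mathcal L_V$ vanishes at $s=1$.

\textit{Step 3 -- Oscillations.} We have $\Lambda(\log K)^2=\Lambda^{1.02}$, and $|e^{-ikt}|\le\Lambda^{0.1}$ for $t\le2r$. So the remainder contributes $O(\Lambda^{-0.28})$ to $\mathcal E_V(t)$. The bracket and all its derivatives in $s$ are $O(\Lambda)$. Since $t\ge t_0$, integrations by parts show that its contribution is negligible.

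For the other terms let $j\in\{0,1,2\}$ and $I(d)=\int\chi(s)\,s\,\mathfrak g^{-j}e^{-ikt}F_k(d)^2ds$. By \eqref{EqSymb} and integrations by parts, for every $m$,
\begin{equation}\label{EqI}
|I(d)|\le C_m\Lambda^{0.1}\min\big((\Lambda d)^{-1/2},(\Lambda d)^{-1}\big)\,\big(1+\Lambda|t-2d|\big)^{-m}.
\end{equation}
Hence the $L^2$ norm of $(\chi_0^2I)(d(\cdot,y))$ is $O(\Lambda^{-1.4})$, uniformly in $y$. By the Cauchy--Schwarz inequality, the two terms which contain $U$ contribute $O(\Lambda^{1.02+0.02-1.4})=o(1)$.

It remains to consider the pairs. If $|2d_{ij}-t|>\Lambda^{-1/2}$, the pair is negligible on both sides of the statement, by \eqref{EqI} and the smoothness of $\chi$. Otherwise $\chi_0(d_{ij})=1$ and $e^{-\eta(2d_{ij}-t)}\to1$. Since $\mathfrak g\sim\frac1{2\pi}\log K$, the second formula in \eqref{EqSymb} gives the stated term.
\end{proof}

\begin{theorem}\label{ThmDist}
Let $\cX\subset M_1$ be a finite set with distinct pairwise distances and $\min_\cX\delta>r_0$. There is a set $\cY\subset M_2$ with $|\cY|=|\cX|$ and $\min_\cY\delta>r_0$, such that $\cX$ and $\cY$ have the same pairwise distances smaller than $r$, counted with multiplicity.
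\end{theorem}

\begin{proof}
Let $\cY$ be the limit set defined above. By Lemma \ref{LemBdry}, Proposition \ref{PropEcho} applies to the four potentials of \eqref{EqIso}, and two of them have no wells. Denote by $d_e$ the distances between the $x_j$, and by $d'_e$ the distances between the $y_j$, which depend on $K$. Denote by $\Theta_e,\Theta'_e$ the corresponding densities.

Let $t$ be one of the $2d_e$ or $2d'_e$, with limit in $(0,2r)$. Along a subsequence, all the numbers $\Lambda(2d_e-t)$ and $\Lambda(2d'_e-t)$ have limits $\theta_e,\theta'_e\in[-\infty,\infty]$. Since $\chi$ is arbitrary, \eqref{EqIso} gives in the limit
\[
\sum_{\theta_e\text{ finite}}\frac{e^{is\theta_e}}{\Theta_e}=\sum_{\theta'_e\text{ finite}}\frac{e^{is\theta'_e}}{\Theta'_e}
\]
for $s\in(1,2)$, hence for all $s$ by analyticity. Take $s=0$. At least one of the sums is nonempty, so both are. The left one has a single term, because the $d_e$ are distinct. All the weights lie in $[4/5,4/3]$, so the right one has a single term too.

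Thus each distance of $\cX$ smaller than $r$ is matched, within $O(1/\Lambda)$, by exactly one pair of points $y_j$. Every pair with limit distance smaller than $r$ arises in this way.
\end{proof}

\section{Reconstruction of the drum}\label{SecGeom}

Theorem \ref{ThmDist} does not say which distance belongs to which pair. We recover this information by replacing each point with a cluster whose size serves as a label.

\begin{lemma}\label{LemLabel}
There is a map $f$ from $\{\delta>r_0\}\subset M_1$ to $\{\delta\ge r_0\}\subset M_2$ which preserves $\min(d,r)$.
\end{lemma}

\begin{proof}
The target is compact. By Tychonoff's theorem it is enough to define $f$ on any finite set $\{x_1,\dots,x_n\}$. Let $m_i=2^{4^{n-i+1}}$. The products $m_im_j$, $i<j$, are distinct powers of $2$, and $m_i>4(\sum_{j>i}m_j)^2$.

Place $m_i$ points within distance $\eps$ of each $x_i$, in such a way that all pairwise distances are distinct. Apply Theorem \ref{ThmDist} and let $\eps\to0$. Along a subsequence, the counting measures of the sets $\cY$ converge to $\nu=\sum_jm'_j\,\delta_{y_j}$, with distinct points $y_j$, integers $m'_1\ge m'_2\ge\cdots$, and $\sum m'_j=\sum m_i$. With $\mu=\sum m_i\delta_{x_i}$, the images of $\mu\otimes\mu$ and $\nu\otimes\nu$ under the distance agree on $[0,r)$. Their atoms at $0$ give $\sum m_j'^2=\sum m_i^2$.

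Let $R=\sum_{i>1}m_i$. Then $m'_1\ge m_1^2/(m_1+R)\ge m_1-R$, so $\sum_{j>1}m'_j\le2R$. It follows that $|m_1'^2-m_1^2|\le4R^2<m_1$, which forces $m'_1=m_1$. By induction $m'_i=m_i$ for all $i$. For each $\rho\in(0,r)$ we now have
\[
\sum_{i<j,\ d(x_i,x_j)=\rho}m_im_j=\sum_{i<j,\ d(y_i,y_j)=\rho}m_im_j .
\]
By the uniqueness of binary expansions, the two sums run over the same pairs. So $x_i\mapsto y_i$ preserves $\min(d,r)$.
\end{proof}

\begin{proof}[Proof of Theorem C]
In the closed case, $f:M_1\to M_2$ is continuous and injective. Its image is compact, and it is open by invariance of domain, so $f$ is a bijection. Both $f$ and $f^{-1}$ preserve small distances, hence lengths of curves, hence all distances. By the Myers--Steenrod theorem, $f$ is a Riemannian isometry.

In the planar case $f$ coincides with a rigid motion on every small disc, hence on each component of $\{\delta>r_0\}$. Every compact connected subset of $M_1$ lies in such a component when $r_0$ is small. Exhausting $M_1$ and passing to a subsequence, we find a rigid motion $f$ with $f(M_1)\subset\overline{M_2}$. The case $v=0$ of the assumption and Weyl's law show that the two domains have the same area. So the open set $M_2\setminus f(\overline{M_1})$ has measure zero and is empty. A Lipschitz domain is the interior of its closure, and therefore $f(M_1)=M_2$.
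\end{proof}

\begin{proof}[Proof of Theorem A]
Theorem B with $v=0$ shows that $L_1$ and $L_2$ are isospectral. The heat trace of $L$ is $\frac{|M|}{4\pi t}+O(1)$ on a closed surface. It is $\frac{|M|}{4\pi t}-\frac{|\partial M|}{8\sqrt{\pi t}}+o(t^{-1/2})$ on a Lipschitz domain \cite{Bro}. So the two drums are both closed or both planar. By Theorem B, Theorem C applies with $C_0=0$.
\end{proof}

\begin{proof}[Proof of Corollary D]
For smooth $v$, the coefficient of $t$ in the expansion of $4\pi\Tr e^{-t(L+v)}$ is $\frac12\|v\|^2+\frac1{90}\int\kappa^2$ \cite{Gil}. If $L_1+v$ and $L_2+w$ are isospectral, with $v$ and $w$ smooth, then $\|w\|^2\le\|v\|^2+\frac1{45}\int_{M_1}\kappa^2$. So Theorem C applies.
\end{proof}

\appendix

\section{Intersection local times of loops}\label{AppLoops}

We prove Lemma \ref{LemLoops}. We adapt to $\widetilde M$ the dyadic decomposition used in the plane by Le Gall \cite{LG}, with martingale differences in place of independent variables.

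\medskip

\textit{Step 1 -- Two independent motions.} Let $\ell$ be the occupation measure of a Brownian motion up to time $s\le1$, with any initial law. The density $\rho$ of $\E\ell^{\otimes m}$ is a sum of $m!$ integrals, over a time simplex, of products of heat kernels. For $1<p<\infty$ we have $\|p_u(x,\cdot)\|_{L^p}\le Cu^{1/p-1}$, so Minkowski's inequality gives
\[
\|\rho\|_{L^p}\le\frac{m!\,(C_ps^{1/p})^m}{\Gamma(1+m/p)} .
\]
For two independent motions of durations $s$ and $s'$ we have $\E\alpha_\eps^m=\langle\rho,(e^{2\eps\Delta})^{\otimes m}\rho'\rangle$. With $p'$ the conjugate exponent, H\"older's inequality yields
\begin{equation}\label{EqMutual}
\|\alpha_\eps\|_{L^m}\le C_p\,m\,s^{1/p}s'^{1/p'} .
\end{equation}
Moreover $\E\alpha_\eps\alpha_{\eps'}=\langle\rho,(e^{2\eps\Delta}\otimes e^{2\eps'\Delta})\rho'\rangle$, with $m=2$, has a limit as $\eps,\eps'\to0$. So $\alpha_\eps$ converges in $L^2$.

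\medskip

\textit{Step 2 -- One stationary motion.} Consider a stationary Brownian motion $(B_u)$ on $[0,t]$. Then $\frac12\iint p_{2\eps}\,d\ell\,d\ell=\sum_I\alpha_I$, where $I$ runs over the dyadic subintervals and $\alpha_I$ is the mutual term of the two halves of $I$. Let $I$ have length $2s=2^{-n}t$. By reversibility, its two halves are independent Brownian motions given the midpoint. By Step 1, $\alpha_I$ converges in $L^2$ and $\E e^{c\alpha_I/s}\le2$.

Let $\mathcal F_I$ be the past up to time $2s$ before the beginning of $I$, and the trivial $\sigma$-field for the first interval. Given $\mathcal F_I$, the path on $I$ has density at most $C/s$ with respect to its stationary law. By Jensen's inequality,
\[
\E\big[e^{\alpha_I/\sigma}\,\big|\,\mathcal F_I\big]\le2\qquad\text{with }\sigma=Cs\log(e/s).
\]
For $u<u'$, the conditional mean of $p_{2\eps}(B_u,B_{u'})$ given the past at time $u$ is $p_{u'-u+2\eps}(B_u,B_u)$. By \eqref{EqDiag},
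\[
\E[\alpha_I\,|\,\mathcal F_I]=a_I+O(s^2),\qquad a_I=\iint\frac{du\,du'}{4\pi(u'-u+2\eps)},
\]
where $u$ and $u'$ run over the two halves of $I$. Split the intervals of level $n$ according to the parity of their position. In each class the variables $\alpha_I-\E[\alpha_I|\mathcal F_I]$ are martingale differences, and Bernstein's inequality gives
\[
\Big\|\sum_{I\text{ of level }n}(\alpha_I-a_I)\Big\|_{L^q}\le Cq\,2^{n/2}\sigma+C2^ns^2 .
\]
These bounds are uniform in $\eps$, and their sum over $n$ is at most $Cq\,t\log(e/t)$. The deterministic part is
\[
\sum_Ia_I-c_\eps t=\int_0^t\frac{t-u}{4\pi(u+2\eps)}\,du-c_\eps t .
\]
It converges as $\eps\to0$ and is $O(t\log(e/t))$ for $\eps\le1$. So $\gamma_\eps$ converges in $L^2$, and $\|\gamma_\eps\|_{L^q}\le Cq\,t\log(e/t)$.

\medskip

\textit{Step 3 -- Loops.} Under $\bar\mu_t$, an arc of duration at most $2t/3$ has a density with respect to the stationary motion which is bounded uniformly in $t\le1$. Cut the loop into three equal arcs. Then $\gamma_\eps$ of the loop is the sum of its values on the three unions of two arcs, minus the sum of its values on the three arcs. So the conclusions of Step 2 hold for one loop. In the same way \eqref{EqMutual} and the convergence of $\alpha_\eps$ hold for two independent loops. For a family of loops, \eqref{EqMutual} with $p=2$ gives
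\[
\|\gamma_\eps\|_{L^q(\bar\mu_\bt)}\le Cq\Big(\sum_it_i\log(e/t_i)+\sum_{i<j}\sqrt{t_it_j}\Big)\le Cq|\bt| .
\]
The bound on $\alpha$ in the lemma is \eqref{EqMutual} with $p=6/5$, and the bound on $\gamma'$ is that of Step 2. Convergence in $L^2$ and the uniform bounds give convergence in every $L^q$. \qed

\section{Absence of resonance at zero energy}\label{AppRes}

We prove Lemma \ref{LemRes}. Since $A_0$ is compact, we must show that $\psi=\Pi A_0\Pi\psi$ implies $\psi=0$. Such a $\psi$ equals $Q\phi$, where $\phi$ is the logarithmic potential of $Q\psi$ plus a constant. Since $\int Q\psi=0$, the function $\phi$ is bounded, and
\[
-\Delta\phi=Q^2\phi,\qquad\int Q^2\phi=0 .
\]
We treat each angular mode separately.

For $\phi=f(r)e^{im\theta}$ with $m\ne0$ we use Bargmann's argument. We have
\[
f(r)=\frac1{2|m|}\int_0^\infty\Big(\frac{\min(r,s)}{\max(r,s)}\Big)^{|m|}Q(s)^2f(s)\,s\,ds .
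\]
Weinstein's sharp inequality \cite{Wei} reads $\|Q\|^2\int u^4\le2\|\nabla u\|^2\|u\|^2$. Testing it on a Gaussian gives $\|Q\|^2\le4\pi$, that is $\int_0^\infty Q^2s\,ds\le2$. The function $f$ tends to $0$ at $0$ and at infinity. At a point where $|f|$ is maximal we get $\max|f|<\max|f|$, unless $f=0$.

Suppose now that $\phi$ is radial and nonzero, and normalize it by $\phi(0)=1$. The function $r\phi'=-\int_0^rQ^2\phi\,s\,ds$ is negative for small $r$ and tends to $0$ at infinity. Let $r_1\in(0,\infty]$ be its first zero. On $(0,r_1)$ the function $\phi$ decreases, and $\int_0^{r_1}Q^2\phi\,s\,ds=0$. So it changes sign exactly once, at some $r_*$. Since $Q$ is strictly decreasing,
\[
\int_0^{r_1}\phi\,Q\,s\,ds=\int_0^{r_1}\phi\,Q^2\Big(\frac1Q-\frac1{Q(r_*)}\Big)s\,ds<0 .
\]
On the other hand, the two equations give $\big(r(\phi Q'-\phi'Q)\big)'=r\phi Q$. So this integral equals $r_1\phi(r_1)Q'(r_1)$, which is positive if $r_1<\infty$ and is understood as $0$ if $r_1=\infty$. This is a contradiction. \qed

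\end{document}
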